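\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{defi}{Definition}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newcommand{\dem}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{\hfill$\Box$\par\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathscr E}
\newcommand{\G}{\mathscr G}
\newcommand{\wt}{\widetilde}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\card}{\operatorname{Card}}

\title{Prescribing the Margulis function in negative curvature\\
and equidistribution to the Riemannian volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

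\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed negatively curved Riemannian manifold. The sphere of
centre $x$ and radius $t$ in its universal cover has volume asymptotic to
$c(x)e^{ht}$. It has been conjectured that the Margulis function $c$ is
constant only if $M$ is locally symmetric, and this is known for
surfaces. We disprove the conjecture in every dimension at least $3$.
Every conformal class close to that of a negatively curved locally
symmetric metric contains a smooth negatively curved metric with constant
Margulis function. Such a metric also exists on every sufficiently pinched
negatively curved closed manifold, hence on manifolds that are not
homotopy equivalent to locally symmetric ones. For these metrics, the
hypersurfaces equidistant to a compact locally convex subset
equidistribute in $M$ to the Riemannian volume.
\end{abstract}

\section{Introduction}

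Let $M$ be a closed connected smooth Riemannian manifold of dimension
$n\geq 2$ with negative sectional curvature. Let $\wt M$ be its universal
cover, $\Ga$ the covering group and $h$ the critical exponent of $\Ga$.
Margulis \cite{Mar} proved that for every $x\in\wt M$ the limit
$$
c(x)=\lim_{t\to+\infty}e^{-ht}\,\vol S(x,t)
$$
exists and is positive, where $S(x,t)$ is the sphere of centre $x$ and
radius $t$. It defines a function on $M$, the {\em Margulis function}.

When $M$ is locally symmetric, $c$ is constant, large spheres
equidistribute in $M$ to the Riemannian volume, and the number of points of
an orbit of $\Ga$ in a large ball is asymptotic to the volume of the ball
divided by that of $M$ (see for instance \cite{EM}). In variable
curvature, Parkkonen and Paulin \cite{PP1} proved that the skinning measures of
the hypersurfaces equidistant to a locally convex subset equidistribute to
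the Bowen-Margulis measure. If one keeps the Riemannian measures of these
hypersurfaces, then their limit in $M$ has density proportional to $c$ (see
Proposition \ref{prop:equid}). Thus the Margulis function is exactly the
obstruction to the validity of the two classical statements in their
original form.

The main conjecture on this function, as stated for instance by Castillon
and Sambusetti \cite[\S 5.2]{CS}, is that {\em $c$ is constant if and
only if $M$ is locally symmetric}. Yue \cite{Yue} proved it for $n=2$, and
showed that $c$ is almost always nonconstant, as Katok had conjectured. See
\cite{Kni} for related results, and \cite{Wu} for an extension to
nonpositively curved surfaces without flat strips.

The conjecture belongs to a family of rigidity statements. If the
horospheres of $\wt M$ have constant mean curvature, then $M$ is locally
symmetric, by \cite{FL,BFL,BCG}. Katok's entropy conjecture gives the same
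conclusion if the Liouville measure has maximal entropy. It is proved for
surfaces in \cite{Kat}, and a proof in higher dimension is announced in
\cite{OAI}. The constancy of $c$ means that at every point, the mean
curvature of the horospheres is equal to $h$ on average for the Patterson
measure (see \cite{Yue} and Equation \eqref{eq:yue}).

In this paper, we show that this last condition is flexible as soon as
$n\geq 3$. The next two theorems are special cases of our main result,
Theorem \ref{theo:main} in Section \ref{sec:main}, which prescribes the
Margulis function by a conformal change of any metric whose curvature is
close to that of a rank one symmetric space.

\begin{theo}\label{theo:sym}
Let $(M,g_0)$ be a closed connected locally symmetric space with negative
curvature and dimension at least $3$. Every smooth metric close enough to
$g_0$ in the $C^\infty$ topology is conformal to a smooth negatively
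curved metric with constant Margulis function. Furthermore, $g_0$ is a
$C^\infty$ limit of metrics that have constant Margulis function and are
not locally symmetric.
\end{theo}

Our estimates do not depend on the volume, the injectivity radius or the
spectral gap of $M$, and no symmetric metric on $M$ is required.

\begin{theo}\label{theo:pinched}
For all $n\geq 2$ and $\eta>0$, there exists $\epsilon>0$ such that every
closed connected $n$-manifold carrying a metric with sectional curvature in
$[-1-\epsilon,-1]$ also carries a smooth metric with sectional curvature in
$[-1-\eta,-1]$ and with constant Margulis function.
\end{theo}

For instance, Theorem \ref{theo:pinched} applies in every dimension
$n\geq4$ to manifolds of Gromov and Thurston \cite{GT}, which are not
homotopy equivalent to any closed locally symmetric space. Hence the
conjecture fails even up to homotopy equivalence. By Ontaneda's
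hyperbolisation \cite[Coro.~1]{Ont}, every closed smooth manifold is
cobordant to one with curvature in $[-1-\epsilon,-1]$. Hence every
cobordism class of dimension at least $2$ contains a negatively curved
manifold whose components have constant Margulis function.

\begin{coro}\label{coro:intro}
In every dimension $n\geq3$, there exist closed negatively curved manifolds
$M$, not locally symmetric, with the following properties.

\noindent(i) For every nonempty proper closed convex subset $C$ of $\wt M$
on which its stabiliser $\Ga_C$ acts cocompactly, the image in $M$ of the
normalised Riemannian measure of $\Ga_C\bs\{y: d(y,C)=t\}$ converges to
$\vol/\vol(M)$ as $t\to+\infty$.

\noindent(ii) For all $x,y\in\wt M$, as $t\to+\infty$, we have
$$
\card\{\ga\in\Ga: d(x,\ga y)\leq t\}\sim\frac{\vol B(x,t)}{\vol(M)}\;.
$$
\end{coro}

Let us describe the proof. We look for a metric $(1+p)g$ for which the
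logarithm $u_p$ of the Margulis function is constant. At a symmetric metric,
the formal linearisation of $p\mapsto u_p$ gains one derivative, by
averaging over directions. At nearby metrics the Patterson measures are in
general singular and we have no such gain, so we do not use an inverse
function theorem. Instead we solve $\lambda p-\tau\Delta p=u_p$ by the
Leray-Schauder method and let $\tau$ and $\lambda$ tend to $0$. This
requires two a priori estimates.

The first one (Section \ref{sec:deriv}) bounds all derivatives of $p$. We
differentiate the eikonal equation of the Busemann functions $b$ and
integrate against the Patterson measure. The leading term is then given by
the quadratic form $\nabla^2b+h\,db\otimes db$, which is positive definite
whatever the regularity of this measure. The argument is in the spirit of
the energy method of Friedrichs \cite{Fri} and Kohn-Nirenberg \cite{KN}, and
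of the pairing between Hamilton-Jacobi and transport equations in mean field
games \cite{LL}. The second estimate (Section \ref{sec:osc}) bounds the
oscillation of $p$ by a nonlocal maximum principle. It uses the fact that
the Patterson measure is almost round at an extremum of $u_p$.

We do not address the uniqueness of $p$, nor the case of metrics whose
curvature is far from that of a symmetric space.

\section{Patterson densities, skinning measures and the Margulis function}
\label{sec:back}

In this section, we recall how the Margulis function is related to Patterson
densities and to equidistribution, and we introduce the metrics considered
afterwards. We use \cite{Rob} as a general reference.

\medskip\noindent{\bf Measures. }
Let $M,\wt M,\Ga,h$ be as in the introduction and let $x_0\in\wt M$. For
$\xi\in\partial_\infty\wt M$, let $b_\xi$ be the Busemann function that
vanishes at $x_0$ and decreases at unit speed along the rays ending at
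$\xi$. The graph of $-\operatorname{grad}b_\xi$ is a stable leaf of the
geodesic flow. Hence, by the stable manifold theorem (see
\cite{HPS,LMM}), $b_\xi$ is smooth and all its derivatives in $x$ are
continuous in $(x,\xi)$. Those of positive order are $\Ga$-equivariant.

Up to a multiplicative constant, there is a unique {\em Patterson density},
that is, a family $(\mu_x)_{x\in\wt M}$ of nonzero finite measures on
$\partial_\infty\wt M$ such that $\ga_*\mu_x=\mu_{\ga x}$ for $\ga\in\Ga$ and
$$
d\mu_x(\xi)=e^{-h\,b_\xi(x)}\,d\mu_{x_0}(\xi)\;.
$$
The total mass $\|\mu_x\|$ is the mass of the skinning measure of $\{x\}$
in the sense of \cite{PP1}. We set
$$
u(x)=\log\|\mu_x\|\qquad\text{and}\qquad\nu_x=\mu_x/\|\mu_x\|\;.
$$
Then $u$ is a smooth function on $M$. With $\Delta=\tr\Hess$,
differentiation under the integral sign gives
\begin{equation}\label{eq:yue}
\Delta u+|du|^2=e^{-u}\Delta e^u=h^2-h\int\Delta b_\xi\;d\nu_x(\xi)\;.
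\end{equation}

Let $C$ be as in Corollary \ref{coro:intro}. Its skinning measure is finite
by cocompactness and nonzero since $C\neq\wt M$. Hence the counting theorem
of Parkkonen and Paulin \cite[Theo.~1]{PP2} gives $a_C>0$ such that for
every $y\in\wt M$, as $t\to+\infty$,
\begin{equation}\label{eq:count}
\mathscr N(y,t)=\card\{\ga\in\Ga_C\bs\Ga:0<d(C,\ga y)\leq t\}
\sim a_C\,\|\mu_y\|\,\frac{e^{ht}}{h}\;.
\end{equation}
Let $\vol_t$ be the image in $M$ of the Riemannian measure of
$\Ga_C\bs\{y:d(y,C)=t\}$. The following statement is a direct consequence
of Equation \eqref{eq:count} (for spheres, see \cite{Mar,Kni}).

\begin{prop}\label{prop:equid}
As $t\to+\infty$, the measure $e^{-ht}\vol_t$ weak-star converges to
$a_C\,e^u\vol$. The Margulis function is proportional to $e^u$. If it is
constant, then Assertions (i) and (ii) of Corollary \ref{coro:intro} hold.
\end{prop}

\dem Let $\psi$ be a positive smooth function on $M$ and
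$I(t)=\int\psi\,d\vol_t$. For a fixed $y_0$, we have
$\mathscr N(y,t)\leq\mathscr N(y_0,t+\operatorname{diam}M)+O(1)$. The coarea
formula and dominated convergence give
$$
\int_0^tI(s)\,ds=\int_M\psi(y)\,\mathscr N(y,t)\,d\vol(y)\sim
a_C\,\frac{e^{ht}}{h}\int_M\psi\,e^u\,d\vol\;.
$$
For $t\geq1$, the equidistant hypersurfaces are $C^{1,1}$ with uniformly
bounded principal curvatures, so that $\log I$ is Lipschitz on
$[1,+\infty[\,$. Thus $\int_t^{t+s}I=s\,I(t)\,e^{O(s)}$. Letting
$t\to+\infty$ and then $s\to0$ proves the first claim. When $C=\{x\}$, the
symmetry of $\mathscr N$ in $x$ and $y$ shows that $a_C$ is proportional to
$\|\mu_x\|$. The other claims follow from this, the first claim and Equation
\eqref{eq:count}.\cqfd

\noindent{\bf Almost symmetric metrics. }
From now on, we fix a rank one symmetric space $S$ of noncompact type and
dimension $n\geq 2$, with maximal sectional curvature $-1$. For a unit
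vector $v$ of $S$, the Jacobi operator $w\mapsto R(w,v)v$ on $v^\perp$ has
eigenvalues $-\kappa^2$ with multiplicities $d_\kappa$, where
$\kappa\in\{1,2\}$ and $d_2\in\{0,1,3,7\}$. We set $h_S=d_1+2d_2$.

Let $(M,g)$ be a closed connected smooth Riemannian $n$-manifold, with
connection $\nabla$ and curvature tensor $R$. For a tensor field $T$, let
$\|T\|_j=\max_{0\leq i\leq j}\sup|\nabla^iT|$. Taylor's formula along
geodesics gives $\|\nabla T\|_0^2\leq c\,\|T\|_0\|\nabla^2T\|_0$, with $c$
depending only on $n$. By iteration,
\begin{equation}\label{eq:interp}
\|T\|_k\leq c_{n,k}\,\|T\|_0^{3/4}\,\|T\|_{4k}^{1/4}\;.
\end{equation}

We say that $g$ is {\em $\epsilon$-close to $S$} if
$\|\nabla R\|_0\leq\epsilon$ and if, for every $x\in M$, some linear isometry
from $T_xM$ to a tangent space of $S$ sends $R_x$ within distance
$\epsilon$ of the curvature tensor of $S$.

For a function $p>-1$ on $M$, let $g_p=(1+p)g$. In what follows, we always
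assume that $g$ is $\delta_0$-close to $S$ and that
$\|p\|_3\leq\delta_0$, where $\delta_0\in\;]0,1[$ is small and depends only
on $S$. The sectional curvatures of $g$ and $g_p$ then lie in
$[-9,-\frac14]$. {\em The objects $h$, $b=b_\xi$, $\nu_x$ and $u=u_p$ will
be those of the metric $g_p$}, and we normalise the Patterson density so
that $u_p$ has zero mean for the volume of $g$. We have
$\frac12\leq h\leq3n$. By comparison, the Hessian of $b$ for $g_p$ lies
between $\frac12(g_p-db\otimes db)$ and $3(g_p-db\otimes db)$. The
connections of $g$ and $g_p$ differ by $O(\delta_0)$. Hence, for
$\delta_0$ small enough and with norms and derivatives taken for $g$,
\begin{equation}\label{eq:basic}
|db|^2=1+p\,,\qquad|\nabla^2b|\leq4n\,,\qquad
\nabla^2b+h\,db\otimes db\geq\tfrac14\,g\;.
\end{equation}

If $p$ is only of class $C^3$, then $(\wt M,g_p)$ is still
$\operatorname{CAT}(-\frac14)$. Its Patterson density exists and is unique
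up to a constant, so that $u_p$ is defined.

\begin{lemm}\label{lem:cont}
The map $p\mapsto u_p$ is continuous from the $C^3$ topology to the $C^0$
topology.
\end{lemm}

\dem The bi-Lipschitz constant between $g_p$ and $g_{p'}$ tends to $1$ as
$p'\to p$. Hence $h$ is continuous in $p$, and the boundaries at infinity
are identified with that of $g$. Assume that
$(p_i,x_i,\xi_i)\to(p,x,\xi)$. The $g_{p_i}$-rays from $x_i$ to $\xi_i$
are uniform quasi-geodesics for $g$, so every limit of them is the
$g_p$-ray from $x$ to $\xi$. Thus $db_\xi(x)$, and therefore $b_\xi(x)$, is
continuous in $(p,x,\xi)$. It follows that every weak-star limit of the
probability measures $\nu_{x_0}$ of $g_{p_i}$ defines a Patterson density
for $g_p$. The lemma follows from the uniqueness of this density.\cqfd

\section{Derivatives of the Busemann functions and of the conformal factor}
\label{sec:deriv}

In this section, all norms, derivatives and volumes refer to $g$, and $p$ is
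smooth unless otherwise stated. For a tensor $F(x,\xi)$ at $x$ that
depends on $\xi$, let $\EE(F)(x)=\int F(x,\xi)\,d\nu_x(\xi)$. If $F$ is
$\Ga$-equivariant, then $\EE(F)$ is a tensor field on $M$. With
$\theta=db-\EE(db)$, we have
\begin{equation}\label{eq:rule}
du=-h\,\EE(db)\qquad\text{and}\qquad
\nabla\,\EE(F)=\EE(\nabla F)-h\,\EE(\theta\otimes F)\;.
\end{equation}
Here the new variable of a covariant derivative is put in the first slot.
We denote by $i_Z$ the contraction of the first slot with a vector $Z$, and
by $\alpha\otimes_sT$ the tensor product with the $1$-form $\alpha$ put in
the $s$-th slot. By the Ricci identities, for every function $\psi$,
\begin{equation}\label{eq:ricci}
\text{permuting the slots of }\nabla^r\psi\text{ changes it by }
O\Big(\sum_{i=1}^{r-2}|\nabla^i\psi|\Big)\,,
\end{equation}
with a constant depending only on $n$, $r$ and $\|R\|_{r-2}$.

Let $Z=\operatorname{grad}b$, and let $B$ be the symmetric endomorphism
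$\nabla^2b$, acting on the first slot of tensors. Given $m\geq3$, we write
$$
V=\nabla^{m-1}b\,,\qquad W=\nabla^mb\,,\qquad
D=1+\sum_{i=1}^{m-1}|\nabla^ib|\;.
$$
Note that $\nabla_ZV=i_ZW$ and that, by Equation \eqref{eq:basic},
\begin{equation}\label{eq:coerc}
\langle BW,W\rangle+h\,|i_ZW|^2\geq\tfrac14\,|W|^2\;.
\end{equation}

\begin{lemm}\label{lem:ident}
Assume that $3\leq m\leq2j-1$ and that $|\nabla^ib_\xi|\leq A$ for all
$\xi$ and $1\leq i\leq j$. With constants depending only on $n,m,A$ and
$\|R\|_m$, we have

\smallskip\noindent(i) $\frac12\nabla^{m-1}p=i_ZW+O(D)$, and
$\nabla^ip=O(D)$ for $1\leq i\leq m-2$;

\smallskip\noindent(ii) $\frac12\langle\nabla^mp,W\rangle=
\frac12Z(|W|^2)+m\,\langle BW,W\rangle+O\big(D(D+|W|)\big)$;

\smallskip\noindent(iii) $\EE(W)=-\frac1h\nabla^mu+
h\sum_{s=1}^m\EE(\theta\otimes_sV)+Y$, where
$|Y|+|\nabla Y|=O(\EE(D))$.
\end{lemm}

\dem Consider a tensor product of derivatives of $b$, each of order
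between $1$ and $m-1$, and of total order at most $m+2$. Since $m+2<2j+2$,
at most one factor has order larger than $j$. Hence the product is $O(D)$.

Assertion (i) follows from this remark and from \eqref{eq:ricci}, by
differentiating the equation $1+p=|db|^2$. If we differentiate it $m$ times,
the only terms not covered by the remark are those whose two factors have
orders $(m+1,1)$ or $(m,2)$. Using \eqref{eq:ricci}, we get
$$
\tfrac12\nabla^mp=\nabla_ZW+\sum_{s=1}^mB_sW+O(D)\;,
$$
where $B_s$ is $\nabla^2b$ acting on the $s$-th slot. As $W$ is symmetric up
to $O(D)$, this gives (ii).

Now differentiate $u=\log\int e^{-hb_\xi}\,d\mu_{x_0}(\xi)$, using Equation
\eqref{eq:rule}. By induction, $\nabla^mu$ is the sum, over the partitions of
the $m$ slots into blocks of sizes $a_1,\dots,a_r$, of $(-h)^r$ times the
joint cumulant of $\nabla^{a_1}b,\dots,\nabla^{a_r}b$ for $\nu_x$. The
partition with one block gives $-h\,\EE(W)$. The $m$ partitions with blocks
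of sizes $1$ and $m-1$ give the covariances $h^2\,\EE(\theta\otimes_sV)$.
The other terms are combinations of products of averages of products of
derivatives of $b$, each of order at most $m-2$, and of total order $m$. The
initial remark applies to them and to their first derivatives. This proves
(iii).\cqfd

\begin{lemm}\label{lem:sup}
For every $m\geq2$, the quantities $\sup_\xi\|db_\xi\|_{m-1}$ and
$\|du_p\|_{m-1}$ are bounded in terms of $n$, $m$, $\|R\|_m$ and $\|p\|_m$.
If $p$ is only of class $C^m$, with $m\geq3$ and $\|p\|_3<\delta_0$, then
$u_p$ belongs to the Sobolev space $W^{m,\infty}(M)$, with the same bound.
\end{lemm}

\dem We bound the derivatives of $b$ by induction on $m$, the case $m=2$
being Equation \eqref{eq:basic}. Let $m\geq3$, and apply Lemma
\ref{lem:ident} with $j=m-1$, so that $D$ is bounded. The function $|W|^2$
attains its maximum on the compact space
$\Ga\bs(\wt M\times\partial_\infty\wt M)$, and $Z(|W|^2)=0$ at a maximum
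point. There, (ii) gives $\langle BW,W\rangle=O(1+|W|)$ and (i) gives
$i_ZW=O(1)$. Hence $W=O(1)$ by Equation \eqref{eq:coerc}. The bound on
$du_p$ follows from Equation \eqref{eq:rule}. The last claim follows by
smooth approximation of $p$ and Lemma \ref{lem:cont}.\cqfd

Let $f$ be a smooth function on $M$ with zero mean. For $\lambda>0$ and
$\tau\geq0$, we consider the equation
\begin{equation}\label{eq:reg}
\lambda\,p-\tau\,\Delta p=u_p-f\;.
\end{equation}
The bounds in the next result do not deteriorate as $\lambda\to0$.

\begin{prop}\label{prop:energy}
There exist an even integer $k\geq n+3$ and $\delta_1\in\;]0,\delta_0[\,$,
depending only on $S$, with the following property. For every $j\geq k$,
there exist $\tau_j\in\;]0,1]$ and $C_j>0$, depending only on $S$, $j$ and
an upper bound for $\|R\|_{j+n+1}$ and $\|df\|_{j+n+1}$, such that if $p$ is a
smooth solution of Equation \eqref{eq:reg} with
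$$
\|p\|_k\leq\delta_1\,,\qquad\|df\|_0\leq\delta_1\,,\qquad
0\leq\tau\leq\tau_j\min\{1,\lambda\}\,,
$$
then $\|p\|_j\leq C_j$.
\end{prop}

\dem We argue by induction on $j$, the case $j=k$ being trivial. Assume the
result for $j$. We will take $\tau_{j+1}\leq\tau_j$, so that
$\|p\|_j\leq C_j$. By Lemma \ref{lem:sup}, the derivatives of $b$ of orders
$1,\dots,j$ are bounded. Since $j\geq n+3$, Lemma \ref{lem:ident} applies
for $3\leq m\leq j+n+2$. In this proof, the letter $c$ denotes constants that
depend only on $n$, and in particular not on $m$. The constants $C$ and those
in $O(\cdot)$ may depend on the same data as $C_{j+1}$.

Fix $x_1\in\wt M$. The formula
$\rho(x)=\sum_{\ga\in\Ga}\cosh^{-3n}d(\ga x,x_1)$ defines a positive $C^1$
function on $M$, with $|d\rho|\leq3n\rho$. We have $\int_M\rho\leq c$ since
the curvature is at least $-9$. For a tensor field $T$ on $M$, let
$[T]=(\int_M\rho\,|T|^2)^{1/2}$. Let us prove by induction on $m$, for
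$j<m\leq j+n+2$, that
$$
\E=\int_M\rho\;\EE(|W|^2)\quad\text{is }O(1)\;.
$$
By induction, $\int\rho\,\EE(D^2)=O(1)$. We call a quantity {\em negligible}
if it is $O(1+\sqrt\E\,)$. By Lemma \ref{lem:ident} (i), $[\nabla^{m-1}p]$ is
negligible and $[\nabla^ip]=O(1)$ for $1\leq i\leq m-2$.

We apply $\EE$ to Lemma \ref{lem:ident} (ii), substitute (iii), where
$h\theta=h\,db+du$, and integrate against $\rho$. Up to a negligible term,
we obtain
\begin{equation}\label{eq:energy}
m\int\rho\;\EE\langle BW,W\rangle=I_0+I_1+I_2+I_3+I_4\;,
\end{equation}
where
\begin{gather*}
I_0=-\frac12\int\rho\;\EE\big(Z(|W|^2)\big),\quad
I_1=\frac12\int\rho\,\langle\nabla^mp,Y\rangle,\quad
I_2=-\frac1{2h}\int\rho\,\langle\nabla^mp,\nabla^mu\rangle,\\
I_3=\frac h2\sum_{s=1}^m\int\rho\,\langle\nabla^mp,\EE(db\otimes_sV)\rangle,
\qquad
I_4=\frac12\sum_{s=1}^m\int\rho\,\langle\nabla^mp,du\otimes_s\EE(V)\rangle\;.
\end{gather*}

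\noindent{\it The terms $I_0$ and $I_1$. } By Equation \eqref{eq:rule},
$$
\operatorname{div}\EE(|W|^2Z)=\EE\big(Z(|W|^2)\big)+
\EE\big(|W|^2(\Delta b-h\,\theta(Z))\big)\;.
$$
Integrating against $\rho$ and using Equation \eqref{eq:basic} gives
$|I_0|\leq c\,\E$. One integration by parts gives
$I_1=O([\nabla^{m-1}p])$, which is negligible.

\smallskip\noindent{\it The term $I_2$. } Let
$\G=\lambda\,[\nabla^mp]^2+\tau\,[\nabla^{m+1}p]^2$. By \eqref{eq:reg} and
\eqref{eq:ricci},
$$
\nabla^mu=\lambda\nabla^mp-\tau\,\Delta\nabla^mp+\nabla^mf+
\tau\,O\Big(\sum_{i=1}^m|\nabla^ip|\Big)\;.
$$
The contribution of $\nabla^mf$ is negligible, after one integration by
parts. Integrating the Laplacian by parts, we get, up to a negligible term,
\begin{align*}
\int\rho\,\langle\nabla^mp,\nabla^mu\rangle&\geq
\G-C\tau\,[\nabla^mp]\big([\nabla^{m+1}p]+[\nabla^mp]+1+\sqrt\E\,\big)\\
&\geq\G-\frac\tau2\,[\nabla^{m+1}p]^2-C\tau\,[\nabla^mp]^2-C\tau\,(1+\E)\;.
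\end{align*}
If $\tau_{j+1}$ is small enough and $\tau\leq\tau_{j+1}\min\{1,\lambda\}$,
this is at least $\frac12\G-1-\E$. As $h\geq\frac12$,
$$
I_2\leq-\frac{\G}{4h}+\E+O(1+\sqrt\E\,)\;.
$$

\noindent{\it The term $I_3$. } By \eqref{eq:ricci}, we may replace
$\otimes_s$ by $\otimes_1$ at the cost of $O(1)$. By Equation
\eqref{eq:rule}, the divergence of $\EE(db\otimes V)$ in the first slot is
$\EE(i_ZW)+O(\EE(D))$. An integration by parts and Lemma
\ref{lem:ident} (i) give, up to negligible terms,
$$
I_3=-\frac{mh}2\int\rho\;\EE\langle\nabla^{m-1}p,i_ZW\rangle
=-mh\int\rho\;\EE(|i_ZW|^2)\;.
$$
This is the term needed to apply Equation \eqref{eq:coerc}.

\smallskip\noindent{\it The term $I_4$. } If $\lambda\geq1$, then
$|I_4|\leq C[\nabla^mp]\leq C\sqrt\G\leq\frac{\G}{4h}+C$. If $\lambda<1$,
then $\|du\|_0\leq c\,\delta_1$ by Equation \eqref{eq:reg}. In this case we
proceed as for $I_3$. Up to negligible terms,
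$$
I_4=-\frac m2\int\rho\,
\langle\nabla^{m-1}p,\,i_{\operatorname{grad}u}\,\EE(W)\rangle
\leq c\,m\,\delta_1\,\E\;.
$$

We insert these estimates in Equation \eqref{eq:energy} and move $I_3$ to the
left-hand side. By Equation \eqref{eq:coerc},
$$
\frac m4\,\E\leq(c+c\,m\,\delta_1)\,\E+O(1+\sqrt\E\,)\;.
$$
Since $c$ depends only on $n$, we may choose $k\geq16c$ and
$\delta_1\leq\frac1{16c}$ from the outset. As $m>k$, we get
$\frac m8\E=O(1+\sqrt\E\,)$, so that $\E=O(1)$. This completes the induction
on $m$.

By Lemma \ref{lem:ident} (i), the derivatives of $p$ of order at most
$j+n+1$ are therefore bounded in $L^2$ on the unit ball of $\wt M$ centred at
$x_1$. This ball is uniformly bi-Lipschitz to the Euclidean one. The scalar
Sobolev inequalities on it and Kato's inequality, applied $n$ times, give
$|\nabla^{j+1}p|(x_1)=O(1)$. Since $x_1$ is arbitrary, the result
follows.\cqfd

\section{Mean curvature of horospheres and oscillation of the conformal
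factor}\label{sec:osc}

The aim of this section is the following estimate.

\begin{prop}\label{prop:osc}
There exist $\delta_2\in\;]0,\delta_0[$ and $C_S>0$, depending only on $S$,
with the following property. Let $0<\delta\leq\delta_2$. Assume that $g$ is
$\delta^2$-close to $S$ and that $\|df\|_1\leq\delta^2$. If $p$ is a smooth
solution of $\lambda p=u_p-f$, with $\lambda>0$ and $\|p\|_3\leq\delta$,
then $\|p\|_0\leq C_S\,\delta^{3/2}$.
\end{prop}

We keep these assumptions throughout the section, with $\delta$ small.
{\em All geometric notions now refer to the metric $g_p=e^{2\phi}g$}, and the
constants in $O(\cdot)$ depend only on $S$. The function $\phi$ and its
derivatives up to order $3$ are $O(\delta)$. For $x\in\wt M$, we identify
$\partial_\infty\wt M$ with $T^1_x\wt M$ by the endpoint map $v\mapsto v_+$,
and we denote by $dw$ the round probability measure on $T^1_x\wt M$. Let
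$\ga_v$ be the geodesic with initial vector $v$.

For a unit vector $v$, the Jacobi operator of $g$ at the $g$-unit vector
$e^\phi v$ has $d_\kappa$ eigenvalues on $v^\perp$ within $O(\delta^2)$ of
$-\kappa^2$. Let $\Pi_\kappa(v)$ be the corresponding spectral projection,
extended by $0$ on $\RR v$, and let $L=\Pi_1+2\Pi_2$. (If $S$ is real
hyperbolic, then $\Pi_2=0$ and $L=\Pi_1$ is the orthogonal projection on
$v^\perp$.) The projection $\Pi_\kappa(v)$ is a smooth function of the
direction of $v$ and of the curvature tensor of $g$ at its base point. Hence
its differential $D\Pi_\kappa$ in $v$ is within $O(\delta^2)$ of the
corresponding one in $S$. Since the curvature of $g$ is $g$-parallel up to
$O(\delta^2)$ and the two connections differ by $O(\delta)$, we have, for every
unit vector field $N$ and unit vector $e$,
\begin{equation}\label{eq:dPi}
\nabla_e\big(\Pi_\kappa(N)\big)=D\Pi_\kappa(N)[\nabla_eN]+O(\delta)\;.
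\end{equation}
In particular, $\Pi_\kappa'=O(\delta)$ along geodesics. By the formula for
the conformal change of the curvature, the Jacobi operator $J_v$ of $g_p$
satisfies, on $v^\perp$,
\begin{equation}\label{eq:jacobi}
J_v+L^2=2\phi\,L^2-\Hess\phi(v,v)\operatorname{Id}-\Hess\phi|_{v^\perp}
+O(\delta^2)=O(\delta)\;.
\end{equation}
We define
\begin{gather*}
F_\kappa(v)=d_\kappa\big(2\kappa^2\phi-\Hess\phi(v,v)\big)
-\tr\big(\Pi_\kappa(v)\Hess\phi\big)\;,\\
G(v)=-\sum_{\kappa=1}^2\int_0^{+\infty}e^{-2\kappa t}\,
F_\kappa(\dot\ga_v(t))\;dt\;.
\end{gather*}

\begin{lemm}\label{lem:horo}
For all $x\in\wt M$ and $v,w\in T^1_x\wt M$, we have
$$
\Delta b_{v_+}(x)=h_S+G(v)+O(\delta^2)\,,\quad G(v)=O(\delta)\,,\quad
G(v)-G(w)=O(\delta\,|v-w|^{1/2})\;.
$$
\end{lemm}

\dem The restriction $U(t)$ of $\Hess b_{v_+}$ to $\dot\ga_v(t)^\perp$
satisfies the Riccati equation $U'=U^2+J$. Hence $E=U-L$ satisfies
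$$
E'=UE+EL+(J+L^2)-L'\;.
$$
As $U\geq\frac12$ and $L\geq1$, we have $|E|'\geq\frac32|E|-O(\delta)$. Since
$E$ is bounded, this implies that $E=O(\delta)$. Differentiating the relations
between orthogonal projections gives $\Pi_\kappa\Pi_{\kappa'}'\Pi_\kappa=0$
for all $\kappa,\kappa'$, so that $\tr(\Pi_\kappa L')=0$. By Equation
\eqref{eq:jacobi}, the bounded function $y_\kappa=\tr(\Pi_\kappa E)$
therefore satisfies
$$
y_\kappa'=2\kappa\,y_\kappa+F_\kappa(\dot\ga_v)+O(\delta^2)\;.
$$
Integrating this equation proves the first claim, since
$\tr U=h_S+y_1+y_2$.

The function $F_\kappa$ is $O(\delta)$, and is $O(\delta)$-Lipschitz on
$T^1\wt M$. The map $v\mapsto\dot\ga_v(t)$ is $O(e^{3t})$-Lipschitz on
$T^1_x\wt M$. Hence $F_\kappa(\dot\ga_v(t))-F_\kappa(\dot\ga_w(t))=
O(\delta\,e^{3t/2}|v-w|^{1/2})$, and the other claims follow.\cqfd

We need the analogous estimate for spheres. Let $A(t)$ be the shape operator
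of $S(x,t)$ at $\ga_w(t)$, so that $A'+A^2+J=0$. Let
$A_0=\sum_\kappa\kappa\coth(\kappa t)\,\Pi_\kappa$. Since $\Pi_1'=-\Pi_2'$,
we have $A_0'+A_0^2-L^2=\tanh(t)\,\Pi_2'=O(\delta)$. Thus $E=A-A_0$ satisfies
$E'=-AE-EA_0+O(\delta)$ and tends to $0$ as $t\to0$. As $A\geq0$ and
$A_0\geq1$, we get
\begin{equation}\label{eq:shape}
A=A_0+O(\delta)\;.
\end{equation}
Let $\Theta(t)=\prod_\kappa(\sinh(\kappa t)/\kappa)^{d_\kappa}$, and write
the volume density in polar coordinates at $x$ as $\Theta(t)\,\omega(t,w)$.
Taking traces in Equation \eqref{eq:shape}, and recalling that $h$ is the
exponential growth rate of the volume, we obtain
\begin{equation}\label{eq:omega}
\partial_t\log\omega=O(\delta)\,,\qquad\omega=e^{O(\delta t)}\,,\qquad
h=h_S+O(\delta)\;.
\end{equation}

\begin{lemm}\label{lem:round}
Let $x\in\wt M$ and $\Phi(t)=\int_{T^1_x\wt M}\phi(\ga_w(t))\,dw$. Then
$$
\int_{T^1_x\wt M}G(w)\,dw=-h_S\,\phi(x)+\sum_{\kappa=1}^2d_\kappa\kappa^2
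\int_0^{+\infty}\frac{\Phi(t)-\phi(x)}{\sinh^2(\kappa t)}\,dt+O(\delta^2)\;.
$$
\end{lemm}

\dem Let $t\geq\delta$, let $N$ be the outer unit normal of $S(x,t)$, and let
$(e_i)$ be an orthonormal basis of $N^\perp$. The vector field
$\Pi_\kappa(N)\operatorname{grad}\phi$ is tangent to $S(x,t)$. Its divergence
on this sphere is $\tr(\Pi_\kappa\Hess\phi)+d\phi(T)$, where, by Equations
\eqref{eq:dPi} and \eqref{eq:shape},
$$
T=\sum_i\nabla_{e_i}\big(\Pi_\kappa(N)\big)e_i
=\sum_iD\Pi_\kappa(N)[A_0e_i]\,e_i+O(\delta)\;.
$$
The last sum differs by $O(\delta^2\coth t)=O(\delta)$ from the same
expression $T^S$ computed in $S$.

The vector $T^S$ is fixed by the stabiliser of $N$ in the full isometry group
of $S$. This stabiliser fixes no nonzero vector of $N^\perp$. Indeed, it
contains $\mathrm O(n-1)$ in the real case, $\mathrm U(\frac n2-1)$ and a
complex conjugation in the complex case,
$\mathrm{Sp}(\frac n4-1)\mathrm{Sp}(1)$ in the quaternionic case, and
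$\mathrm{Spin}(7)$ acting on $\RR^8\oplus\RR^7$ in the octonionic case. So
$T^S$ is a multiple of $N$. Differentiating $\Pi_\kappa(v)v=0$ gives
$\langle T^S,N\rangle=-\tr(\Pi_\kappa A_0)=-d_\kappa\kappa\coth(\kappa t)$.
The divergence theorem on $S(x,t)$ now yields
$$
\int\Big(\tr(\Pi_\kappa\Hess\phi)-d_\kappa\kappa\coth(\kappa t)\,d\phi(N)
+O(\delta^2)\Big)\,\omega(t,w)\,dw=0\;.
$$
The expression in parentheses is $O(\delta\coth t)$, and
$\omega-1=O(\delta t\,e^{t/2})$ by Equation \eqref{eq:omega}. Hence
$$
\int\tr\big(\Pi_\kappa(\dot\ga_w(t))\Hess\phi\big)\,dw=
d_\kappa\kappa\coth(\kappa t)\,\Phi'(t)+O(\delta^2e^t)\;.
$$
For $t\leq\delta$, the left-hand side and the main term on the right are both
$O(\delta)$, since $\Phi'(0)=0$ and $\Phi''=O(\delta)$. Therefore
$$
\int G\,dw=-\sum_\kappa d_\kappa\int_0^{+\infty}e^{-2\kappa t}
\big(2\kappa^2\Phi-\Phi''-\kappa\coth(\kappa t)\,\Phi'\big)\,dt+O(\delta^2)\;.
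$$
Write $\Phi=\phi(x)+\Psi$, where $\Psi(0)=\Psi'(0)=0$. The constant $\phi(x)$
contributes $-h_S\phi(x)$. Integrating by parts, $\Psi$ contributes
$$
\sum_\kappa d_\kappa\kappa^2\int_0^{+\infty}e^{-2\kappa t}
\Big(2+2\coth(\kappa t)+\frac1{\sinh^2(\kappa t)}\Big)\Psi(t)\,dt\;.
$$
The identity $2\sinh^2s+2\sinh s\cosh s+1=e^{2s}$ concludes the proof.\cqfd

We do not know that $\nu_x$ is close to the round measure at every point. The
next lemma gives the comparison we need at the extrema of $u-f$.

\begin{lemm}\label{lem:extremum}
If $u-f$ attains its global maximum or its global minimum at $x$, then
$$
\int G\,d\nu_x=\int G\,dw+O(\delta^{3/2})\;.
$$
\end{lemm}

\dem Let $r=8\log\frac1\delta$. For $v,w\in T^1_x\wt M$, let
$\psi_v=e^{-h(b_{v_+}-\,b_{v_+}(x))}$ and $P(v,w)=\psi_v(\ga_w(r))$. We first
show that $P$ is an approximate identity.

By Lemma \ref{lem:horo} and Equation \eqref{eq:omega}, we have
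$\Delta\psi_v=h(h-\Delta b_{v_+})\psi_v=O(\delta)\,\psi_v$. Let
$a(t)=\int\psi_v(\ga_w(t))\,\omega(t,w)\,dw$. By the divergence theorem in
the ball $B(x,t)$,
$$
a'(t)=\frac1{\Theta(t)}\int_0^t\Theta(s)\int\Delta\psi_v(\ga_w(s))\,
\omega(s,w)\,dw\,ds+O(\delta)\,a(t)\;.
$$
Since $\int_0^t\Theta\leq\Theta(t)$, we get
$a'(t)=O(\delta\max_{[0,t]}a)$. As $a(0)=1$, Gronwall's lemma and Equation
\eqref{eq:omega} give
\begin{equation}\label{eq:mass}
\int P(v,w)\,dw=1+O(\delta r)\;.
\end{equation}
By comparison with the constant curvature $-\frac14$,
$$
b_{v_+}(\ga_w(r))-b_{v_+}(x)\geq
2\log\Big(\cosh\frac r2-\langle v,w\rangle\sinh\frac r2\Big)
\geq r+4\log\frac{|v-w|}2\;.
$$
Hence $P(v,w)\leq e^{-hr/2}\leq\delta^2$ when $|v-w|\geq2\delta$. With Equation
\eqref{eq:mass} and Lemma \ref{lem:horo}, this gives
\begin{equation}\label{eq:approx}
\int P(v,w)\,G(w)\,dw=G(v)+O(\delta^{3/2})\;.
\end{equation}

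By the definition of a Patterson density,
$$
q(w)=\int P(v,w)\,d\nu_x(v)=e^{u(\ga_w(r))-u(x)}\;.
$$
By Equation \eqref{eq:mass}, $\int q\,dw=1+O(\delta r)$. Since
$df=O(\delta^2)$, we have $q\leq1+O(\delta r)$ everywhere if $x$ is a maximum
point of $u-f$, and $q\geq1-O(\delta r)$ everywhere if $x$ is a minimum point.
In both cases, $\int|q-1|\,dw=O(\delta r)$. Integrating Equation
\eqref{eq:approx} against $\nu_x$ and using $G=O(\delta)$ proves the
lemma.\cqfd

\noindent{\bf Proof of Proposition \ref{prop:osc}. }
Let $x$ be a global maximum point of $p$. It is also one of $\phi$ and of
$u-f=\lambda p$. Thus $du=df$ and $\Delta u\leq\Delta f$ at $x$, and Equation
\eqref{eq:yue} gives $h\leq\int\Delta b_\xi(x)\,d\nu_x(\xi)+O(\delta^2)$. We
apply Lemmas \ref{lem:horo}, \ref{lem:extremum} and \ref{lem:round} in turn.
Since $\Phi\leq\phi(x)$, we get
$$
h\leq h_S\,(1-\max\phi)+O(\delta^{3/2})\;.
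$$
The same argument at a minimum point gives
$h\geq h_S\,(1-\min\phi)-O(\delta^{3/2})$. Hence
$\max\phi-\min\phi=O(\delta^{3/2})$. As $p=(u_p-f)/\lambda$ has zero mean for
$g$, it vanishes somewhere, and the result follows.\cqfd

\section{Prescribing the Margulis function}\label{sec:main}

In this section, norms and derivatives again refer to $g$. We prove our main
result and deduce the statements of the introduction.

\begin{theo}\label{theo:main}
Let $S$ be a rank one symmetric space of noncompact type. There exists an
integer $N$ such that for all $\Lambda,\eta>0$, there exists $\epsilon>0$ with
the following property. Let $(M,g)$ be a closed connected smooth Riemannian
manifold which is $\epsilon$-close to $S$, with $\|R\|_N\leq\Lambda$. Let $f$
be a smooth function on $M$ with $\|df\|_1\leq\epsilon$ and
$\|df\|_N\leq\Lambda$. Then there exists a smooth function $p$ on $M$, with
$\|p\|_3\leq\eta$, such that the metric $(1+p)g$ is negatively curved and its
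Margulis function is a constant multiple of $e^f$.

Furthermore, for every $j$, the norm $\|p\|_j$ is bounded in terms of $S$, $j$
and bounds on finitely many derivatives of $R$ and $df$.
\end{theo}

\dem We may assume that $f$ has zero mean. Let $k,\delta_1,\tau_j,C_j$ be
given by Proposition \ref{prop:energy}, and $\delta_2,C_S$ by Proposition
\ref{prop:osc}. Let $N=5k$, so that $C_{4k}$ depends only on $S$ and
$\Lambda$. Since $\frac32\cdot\frac34>1$, we may choose a positive
$\delta\leq\min\{\eta,\delta_1,\delta_2\}$, depending only on
$S,\Lambda,\eta$, such that
\begin{equation}\label{eq:choice}
c_{n,k}\,(C_S\,\delta^{3/2})^{3/4}\,C_{4k}^{1/4}<\delta\;,
\end{equation}
where $c_{n,k}$ is as in Equation \eqref{eq:interp}. We take
$\epsilon=\delta^2$.

Let $\mathscr B$ be the Banach space of $C^k$ functions on $M$ with zero mean,
and let $\Omega=\{p\in\mathscr B:\|p\|_k<\delta\}$. For
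$p\in\overline\Omega$ and $\lambda,\tau>0$, let
$$
T_{\lambda,\tau}(p)=(\lambda-\tau\Delta)^{-1}(u_p-f)\qquad\text{and}\qquad
T_{\infty,\tau}(p)=0\;.
$$
By Lemma \ref{lem:sup}, the functions $u_p-f$ for $p\in\overline\Omega$ are
bounded in $W^{k,\infty}(M)$. By the maximum principle,
$(\lambda-\tau\Delta)^{-1}$ has norm at most $\frac1\lambda$ on $L^\infty(M)$,
and it commutes with $\Delta$. Hence there is a constant $C_M$, which may
depend on $(M,g,f)$, such that $q=T_{\lambda,\tau}(p)$ satisfies
\begin{equation}\label{eq:resolv}
\|q\|_0\leq\frac{C_M}\lambda\qquad\text{and}\qquad
\|\Delta^{\frac k2+1}q\|_{L^\infty}\leq\frac{C_M}\tau\;.
\end{equation}
As $q$ has zero mean, the elliptic $L^r$ estimates with $r>n$ bound $q$ in
$C^{k+1}$, for fixed $\tau$, uniformly in $p$ and $\lambda$. Thus the map
$(\lambda,p)\mapsto T_{\lambda,\tau}(p)$ from
$]0,\infty]\times\overline\Omega$ to $\mathscr B$ has relatively compact
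image. It is continuous with values in $C^0$ by Lemma \ref{lem:cont} and
Equation \eqref{eq:resolv}, hence with values in $\mathscr B$.

The fixed points of $T_{\lambda,\tau}$ are the solutions of Equation
\eqref{eq:reg} in $\overline\Omega$. They are smooth: if $p\in C^j$ with
$j\geq k$, then $u_p\in W^{j,\infty}$ by Lemma \ref{lem:sup}, and so
$p\in C^{j+1}$.

\smallskip
Fix $\lambda_0>0$. We claim that if $\tau$ is small enough, then
$T_{\lambda,\tau}$ has no fixed point on $\partial\Omega$ for any
$\lambda\in[\lambda_0,\infty]$. Otherwise, there are $\tau^{(i)}\to0$, finite
$\lambda^{(i)}\geq\lambda_0$ and corresponding solutions $p_i$ of Equation
\eqref{eq:reg} with $\|p_i\|_k=\delta$. For every $j\geq k$, Proposition
\ref{prop:energy} gives $\|p_i\|_j\leq C_j$ for $i$ large enough. Up to
extraction, $p_i$ converges in the $C^\infty$ topology to a function $p$ with
$\|p\|_k=\delta$ and $\|p\|_{4k}\leq C_{4k}$, and $\lambda^{(i)}$ converges to
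some $\lambda\in[\lambda_0,\infty]$. Since $p\neq0$, Equation
\eqref{eq:resolv} shows that $\lambda$ is finite. By Lemma \ref{lem:cont},
$\lambda p=u_p-f$. Proposition \ref{prop:osc} gives
$\|p\|_0\leq C_S\,\delta^{3/2}$. Then $\|p\|_k<\delta$ by Equations
\eqref{eq:interp} and \eqref{eq:choice}, a contradiction.

By the homotopy invariance of the Leray-Schauder degree \cite{LS}, for $\tau$
small enough, the degree of $\operatorname{Id}-T_{\lambda_0,\tau}$ on $\Omega$
at $0$ equals that of $\operatorname{Id}-T_{\infty,\tau}=\operatorname{Id}$,
which is $1$. So $T_{\lambda_0,\tau}$ has a fixed point in $\Omega$.

\smallskip
For every integer $i\geq1$, we thus have a smooth solution $p_i\in\Omega$ of
Equation \eqref{eq:reg} with $\lambda=1/i$ and some $\tau\leq1/i^2$. By
Proposition \ref{prop:energy} again, up to extraction, $p_i$ converges in the
$C^\infty$ topology to a function $p$ with $\|p\|_k\leq\delta$ and
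$\|p\|_j\leq C_j$ for all $j\geq k$. By Lemma \ref{lem:cont}, we have $u_p=f$.
The theorem now follows from Proposition \ref{prop:equid}.\cqfd

\noindent{\bf Proof of Theorem \ref{theo:sym}. }
Up to rescaling, the universal cover of $(M,g_0)$ is a space $S$ as above.
Every metric $g$ close enough to $g_0$ in the $C^{N+2}$ topology satisfies the
assumptions of Theorem \ref{theo:main}, with $f=0$ and a fixed $\Lambda$. This
proves the first claim.

There is a sequence of metrics $g_i$ converging to $g_0$ in the $C^\infty$
topology, none of which is locally conformally equivalent to $S$. If $n=3$, it
suffices to make the Cotton tensor nonzero at one point. If $n\geq4$, the
multiples of the $\mathrm O(n)$-translates of the Weyl tensor of $S$ form a
set of dimension at most $1+\frac{n(n-1)}2$. This is less than the dimension
$\frac{n(n+1)(n+2)(n-3)}{12}$ of the space of Weyl tensors, so a small
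perturbation moves the Weyl tensor at one point out of this set.

For $i$ large, Theorem \ref{theo:main} provides metrics $(1+p_i)g_i$ with
constant Margulis function, where $p_i$ tends to $0$ in $C^3$ and is bounded in
every $C^j$. These metrics converge to $g_0$ in the $C^\infty$ topology. If
one of them were locally symmetric, it would be isometric to a multiple of
$g_0$ by Mostow's rigidity theorem, contrary to the choice of $g_i$.\cqfd

Corollary \ref{coro:intro} follows from Theorem \ref{theo:sym} and
Proposition \ref{prop:equid}.

\medskip\noindent{\bf Proof of Theorem \ref{theo:pinched}. }
Starting from a metric with sectional curvature in $[-1-\epsilon,-1]$, where
$\epsilon\leq1$, consider the normalised Ricci flow
$\partial_tg=-2\operatorname{Ric}-2(n-1)g$. By the smoothing estimates of
\cite{BMR,Shi}, it exists up to a time $t_0>0$ depending only on $n$, with
curvature bounded in terms of $n$. Moreover, at time $t_0$, each $\|R\|_j$ is
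bounded in terms of $n$ and $j$.

Let $E$ be the difference between $R$ and the tensor of constant curvature
$-1$. The latter is a stationary point of the reaction term in the evolution
equation of the curvature. Hence $\partial_t|E|^2\leq\Delta|E|^2+c\,|E|^2$,
with $c$ depending only on $n$. By the maximum principle, $E=O(\epsilon)$ at
time $t_0$. By interpolation, $\nabla R=\nabla E=O(\sqrt\epsilon\,)$. Thus the
metric at time $t_0$ is $O(\sqrt\epsilon\,)$-close to the real hyperbolic
space, with $\|R\|_N$ bounded in terms of $n$.

For $\epsilon$ small enough, Theorem \ref{theo:main} with $f=0$ gives a metric
with constant Margulis function and with sectional curvature as close to $-1$
as we wish. Rescaling it concludes the proof.\cqfd

\end{document}
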